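\documentclass[11pt,a4paper,reqno]{article}
\usepackage{amsfonts,amsmath,amssymb}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\add}{\operatorname{add}}
\newcommand{\coh}{\operatorname{coh}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\rk}{\operatorname{rk}}
\renewcommand{\mod}{\operatorname{mod}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Mod}{\mathfrak{M}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\B}{\mathsf{B}}
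\newcommand{\eop}{\hfill $\Box$ \bigskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{The Craw--Ishii conjecture for noncommutative crepant resolutions of threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider moduli spaces of stable modules over a noncommutative crepant resolution $\Lambda=\End_R(M)$ of a Gorenstein threefold $\Spec R$.
The Craw--Ishii conjecture, in its general form, predicts that every projective crepant resolution of $\Spec R$ is such a moduli space. This is known for skew group algebras, for dimer algebras and for compound Du Val singularities. We prove it for every $\Lambda$.
More generally, a minimal model is a fine moduli space of modules over any modification algebra to which it is derived equivalent.
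The proof identifies the obstruction to an extension of $M$ being a partial tilting bundle with a space of morphisms that factor through sheaves on the exceptional fibres, and removes it by a choice of slopes.
We also describe the tautological line bundles explicitly and treat crepant partial resolutions.
\end{abstract}

\section{Introduction}

Noncommutative crepant resolutions were defined by Van den Bergh \cite{V}, following the work of Bridgeland, King and Reid on the McKay correspondence \cite{BKR}.
Let $R$ be a normal Gorenstein domain of dimension three, which is either finitely generated over $\CC$ or a complete local $\CC$-algebra with residue field $\CC$, and put $X=\Spec R$.
A non-zero reflexive $R$-module $M$ is {\it modifying} if $\Lambda=\End_R(M)$ is a maximal Cohen--Macaulay $R$-module \cite{IW1}. If $\Lambda$ also has finite global dimension, it is a {\it noncommutative crepant resolution} (NCCR).
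A decomposition $M=M_1\oplus\cdots\oplus M_n$ gives a dimension vector $v=(\rk M_i)_i$, and each generic stability parameter $\theta$ gives a moduli space $\Mod_\theta$ of $\theta$-stable $\Lambda$-modules of dimension vector $v$.
For an NCCR, the component of $\Mod_\theta$ that dominates $X$ is a projective crepant resolution \cite{V}.

The converse question is whether {\it every} projective crepant resolution is obtained from one given $\Lambda$ by varying $\theta$.
For the skew group algebra of a finite subgroup of ${\rm SL}_3(\CC)$ this is the Craw--Ishii conjecture. It was proved for abelian groups by Craw and Ishii \cite{CI} and for all groups by Yamagishi \cite{Y}.
The same statement was proved for consistent dimer models by Ishii and Ueda \cite{IU}, and for compound Du Val singularities by Wemyss \cite{W}, who also allows singular minimal models. These proofs start from one moduli space and reach the others by crossing walls.
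The relation between modifying modules and bundles has also been studied for morphisms with one-dimensional fibres \cite{Ka,To} and for cones over del Pezzo surfaces \cite{NV}.
To our knowledge the question has remained open for a general NCCR. In this paper we answer it, by constructing the universal family directly on the given resolution.

The method resembles the work of Beaudet, Br\"ustle and Todorov on cluster-tilted algebras \cite{BBT}. They identify a homological defect of the functor $\Hom(T,-)$ with an ideal of morphisms that factor through an object. They then confine the objects where this ideal is non-zero to the intersection of the supports of two Hom functors.
We take two analogous steps on a minimal model $Y$ of $X$, although we do not apply their theorem itself.
To an extension $\M$ of $M$ to $Y$ we attach a sheaf $\Q$ of polar parts. For a sheaf $C$ supported on closed fibres we let $I_C$ be the space of morphisms $\M\to\Q$ that factor through $\add C$.
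We show that $\M$ is a vector bundle without higher self-extensions precisely when all $I_C$ vanish. We then choose $\M$ so that a torsion pair separates the supports of $\Hom(\M,-)$ and $\Hom(-,\Q)$. The same torsion pair supplies $\theta$.

Minimal models and full decompositions are defined in Section \ref{prelim}. Every projective crepant resolution is a minimal model, and in the complete local case the decomposition into indecomposables is full. The result is as follows.

\begin{thm}\label{main}
Let $Y$ be a minimal model of $X$, let $M=M_1\oplus\cdots\oplus M_n$ be a modifying module with a full decomposition, and put $\Lambda=\End_R(M)$.
Assume that $\Lambda$ is an NCCR, or that $\Lambda$ is derived equivalent to $Y$.
Then there is a generic $\theta$ such that $Y\cong \Mod_\theta$ over $X$, and the dual of the universal family is a tilting bundle with endomorphism algebra $\Lambda$.

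In particular, every projective crepant resolution of $X$ is a fine moduli space of stable modules over every NCCR of $R$.
\end{thm}

A tilting bundle induces a derived equivalence, so the hypothesis is also necessary. The isomorphism is with the whole scheme $\Mod_\theta$, not only with one component.

Two ideas are borrowed. The extension of a reflexive sheaf across a negative divisor with its slopes in a prescribed window is due, for the blow-up of a smooth point, to Chen and Sun \cite{CS}. The tilt of coherent sheaves at a slope is the one used for stability conditions in \cite{Br,BM}.

The last section contains an example, a description of the summands of rank one of the tilting bundle, and the extension of the theorem to crepant partial resolutions.

\section{Preliminaries}\label{prelim}

\begin{defn}
A minimal model of $X$ is a projective birational morphism $\pi:Y\to X$ such that $Y$ is normal, Gorenstein and $\mathbb Q$-factorial with terminal singularities, and $\omega_Y\cong\pi^*\omega_X$.
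\end{defn}

The singular locus of $Y$ is then a finite set of closed points, at which $Y$ is a hypersurface.
A vector bundle $\M$ on $Y$ is {\it partial tilting} if $\Ext^i(\M,\M)=0$ for $i>0$. It is {\it tilting} if it also generates the derived category of quasi-coherent sheaves.
We call $Y$ and $\Lambda$ {\it derived equivalent} if there is a $\CC$-linear triangle equivalence $D^b(\coh Y)\simeq D^b(\mod\Lambda)$.

Modules are right modules. Let $e_i\in\Lambda$ be the idempotent of $M_i$. A $\Lambda$-module $V$ of finite length has dimension vector $(\dim_\CC Ve_i)_i$.

\begin{defn}
The decomposition $M=M_1\oplus\cdots\oplus M_n$ is full if, for every finitely generated projective $\Lambda$-module $P$, the function $V\mapsto\dim\Hom_\Lambda(P,V)$ on modules of finite length is an integral linear form in the dimension vector.
\end{defn}

\begin{rem}\rm
The function $\dim\Hom_\Lambda(P,-)$ is the rank of an idempotent matrix, so it is constant in connected families of modules.
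If $\Lambda$ is non-negatively graded with $\Lambda_0=\bigoplus\CC e_i$, every module of finite length degenerates to a $\Lambda_0$-module, and so the decomposition is full. This covers McKay quivers and consistent dimer models.

For any finitely generated $R$, the simple $\Lambda$-modules have bounded dimension and thus lie in finitely many connected families. The functions $\dim\Hom_\Lambda(P,-)$ therefore generate a finitely generated group. So a decomposition becomes full after finitely many objects of $\add M$ are added to $M$, which does not change the category $\mod\Lambda$.
\end{rem}

Let $\theta$ be a real linear form on $\ZZ^n$. A module $V$ with $\theta(V)=0$ is {\it $\theta$-semistable} if $\theta(V')\geq0$ for all submodules $V'$, and {\it $\theta$-stable} if $\theta(V')>0$ for all $0\neq V'\subsetneq V$.
A form $\theta$ with $\theta(v)=0$ is {\it generic} if $\theta(w)\neq0$ for all dimension vectors $0<w<v$. If $v$ is indivisible, the generic forms make up finitely many open rational polyhedral cones, the {\it chambers}, whose closures cover $v^\perp$.

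We shall use three known results.

\begin{thm}[{\cite{Ki}, \cite[Section 6.2]{V}}]\label{King}
Let $\theta$ be integral and generic. There is a projective $R$-scheme $\Mod_\theta$ whose points with values in an $R$-scheme $S$ are the $\Lambda\otimes_R\OO_S$-modules that are locally free over $S$ and have $\theta$-stable geometric fibres of dimension vector $v$, up to isomorphism and twist by line bundles on $S$.
\end{thm}

\begin{thm}[{\cite{D}, see \cite[Theorem 2.10]{IW2}}]\label{Dao}
Let $S$ be a three-dimensional local hypersurface ring containing a field. If $S$ is $\mathbb Q$-factorial with at most an isolated singularity, then every modifying $S$-module is free.
\end{thm}

Let $\coh_cY$ be the category of coherent sheaves supported on finitely many closed fibres of $\pi$. We write $D^b_c(Y)$ and $D^-_c(Y)$ for the categories of bounded and of bounded above complexes with cohomology in $\coh_cY$.
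Since $\pi^!\OO_X\cong\OO_Y$, Grothendieck duality for $\pi$ and local duality over $R$ give the following.

\begin{lem}\label{duality}
{\rm (a)} Let $\Sigma\subset X$ be a finite set of closed points, $Z=\pi^{-1}(\Sigma)$, and $J$ the sum of the injective hulls of the residue fields at $\Sigma$. For every coherent sheaf $\G$,
\[ \Ext^i_Z(\G,\OO_Y)\cong\Hom_R(H^{3-i}(Y,\G),J). \]
{\rm (b)} If $P$ is perfect and $K\in D^b_c(Y)$, then $\Hom(K,P)\cong\Hom(P,K[3])^*$.
\end{lem}

Fix an ample Cartier divisor $H$ on $Y$ and an irrational number $s$. For $C\in\coh_cY$ write
\[ \chi(C(kH))=\tfrac12\, r(C)k^2+d(C)k+\chi(C), \qquad \delta(C)=d(C)-s\,r(C). \]
The functions $r$, $d$ and $\delta$ are additive. As $r$ and $d$ take rational values, $\delta(C)=0$ holds for a sheaf $C$ exactly when $C$ has finite length.

Let $\T\subset\coh_cY$ consist of the sheaves all of whose quotients have $\delta\geq0$. Let $\F\subset \coh_cY$ consist of the sheaves all of whose non-zero subsheaves have $\delta<0$. The non-zero sheaves in $\F$ are pure of dimension two.
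The Harder--Narasimhan filtration for the slope $d/r$ \cite[Section 1.6]{HL} shows that $(\T,\F)$ is a torsion pair.
By \cite{HRS} it defines a non-degenerate $t$-structure on $D^-_c(Y)$, whose heart $\B$ consists of the complexes $B$ with $H^{-1}(B)\in\F$, $H^0(B)\in\T$ and no other cohomology. We write $H^i_\B$ for its cohomology functors. From the definitions,
\begin{equation}\label{positive}
\delta(B)\geq0 \ \mbox{ for } B\in\B, \mbox{ with equality only if $B$ is a sheaf of finite length.}
\end{equation}

Let $E$ be the union of the prime divisors $E_j$ of $Y$ that $\pi$ contracts to closed points. It may be empty.

\begin{lem}\label{divisor}
There is an effective Cartier divisor $D$ with support $E$ such that $\delta(C(-D))\geq\delta(C)+r(C)$ for all $C\in\coh_cY$.
If $C$ is pure of dimension two, then $C(-kD)\in\T$ and $C(kD)\in\F$ for $k\gg0$.
\end{lem}

{\bf Proof.}
Since $\pi$ is birational and $X$ is affine, $\OO(-H)$ has a non-zero section. Since $Y$ is $\mathbb Q$-factorial, we can write $-mH\sim D+D'$ with $m\geq1$ and $D,D'$ effective Cartier divisors, where $D$ is supported in $E$ and $D'$ contains no $E_j$. Then
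\[ -D\cdot H\cdot E_j=mH^2\cdot E_j+D'\cdot H\cdot E_j\geq H^2\cdot E_j>0. \]
In particular $D$ contains every $E_j$.
Let $[C]$ be the two-dimensional cycle of $C$. We have $r(C(-D))=r(C)=H^2\cdot[C]$ and $d(C(-D))=d(C)-D\cdot H\cdot[C]$, which gives the inequality.
The last statement follows, because the slopes of the subsheaves of a pure sheaf are bounded above and those of its quotients are bounded below.
\eop

Put $\N=(\pi^*M)^{\vee\vee}$. The next lemma rests on the argument of Artin and Verdier \cite{AV} for surfaces. We repeat it because our residue fields need not be algebraically closed.

\begin{lem}\label{generic}
Let $\Sigma\supset\pi(E)$ be a sufficiently large finite set of closed points of $X$, and let $U=Y\setminus\pi^{-1}(\Sigma)$. Then $\N$ is locally free on $U$, and
\[ H^0(U,\sEnd\,\N)=\Lambda,\qquad H^1(U,\sEnd\,\N)=0. \]
\end{lem}

{\bf Proof.}
We claim that over every non-maximal prime $\mathfrak p$ of $R$ the sheaf $\N$ is locally free and the natural map $\Lambda\to {\rm R}\pi_*\sEnd\,\N$ is an isomorphism.
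This is clear in height at most one.

In height two, $W=Y\times_X\Spec R_{\mathfrak p}$ is a regular surface with trivial canonical sheaf, so $H^1(W,\OO_W)=0$ by \cite[Theorem 2.3]{L}. Let $W_0$ be its closed fibre, and let $\G$ be the pull-back of $M_{\mathfrak p}$ to $W$ modulo torsion. Then $\G$ is globally generated, so $H^1(\G)=0$. Since $M_{\mathfrak p}$ is reflexive,
\[ M_{\mathfrak p}\subset H^0(\G)\subset H^0(\G^{\vee\vee})\subset H^0(W\setminus W_0,\G)=M_{\mathfrak p}. \]
Hence the sheaf $\G^{\vee\vee}/\G$, which has finite length, has no sections. So $\G=\N|_W$, and this sheaf is locally free with endomorphism ring $\Lambda_{\mathfrak p}$.
We also get $H^1_{W_0}(\G)=0$, so $H^1(\G^\vee)=0$ by duality on $W$. As $\sEnd\,\G$ is a quotient of a sum of copies of $\G^\vee$, the claim follows.

The locus in $X$ where the claim fails is closed, so it is a finite set of closed points. If $\Sigma$ contains it, then $H^i(U,\sEnd\,\N)=H^i(X\setminus\Sigma,\Lambda)$. The lemma follows because $\Lambda$ has depth three at each closed point.
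\eop

We fix such a set $\Sigma$ and put $Z=\pi^{-1}(\Sigma)$. We are free to enlarge $\Sigma$. Let
\[ \PP=\bigcup_{k\geq0}\OO(kD)/\OO. \]
The part of $Z$ outside $E$ has codimension at least two. So the local cohomology sheaves of a reflexive sheaf $\G$ satisfy
\begin{equation}\label{local}
\HH^0_Z(\G)=0,\qquad \HH^1_Z(\G)=\G\otimes\PP.
\end{equation}

\begin{defn}
A lattice is a reflexive coherent subsheaf $\M$ of the sheaf of rational sections of $\N$ that agrees with $\N$ outside $E$. Its sheaf of polar parts is $\Q=\sHom(\M^\vee,\PP)$.
For $C\in\coh_cY$, the factorization space $I_C$ consists of the morphisms $\M\to\Q$ that factor through an object of $\add C$.
\end{defn}

The sheaf $\Q$ is a union of objects of $\coh_cY$, so $\Hom(\M,\Q)$ is the union of the spaces $I_C$.
If $\M$ is locally free, then $\Q=\M\otimes\PP$. Choosing $Z$ to contain the support of $C$, we then obtain from (\ref{local})
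\begin{equation}\label{shift}
\Hom(C,\Q)=\Hom(C,\M[1]).
\end{equation}
In this case $I_C$ is thus spanned by the elements that come from pairs of morphisms $\M\to C\to\M[1]$.

\section{Proof of the main theorem}

We keep the notation of Section \ref{prelim}. In the first two subsections $M$ is an arbitrary modifying module. The hypothesis of Theorem \ref{main} enters in \ref{generation}.

\subsection{A lattice $\M$ is a partial tilting bundle precisely when all $I_C$ vanish, and then $\End(\M)=\Lambda$.}\label{criterion}

{\bf Proof.}
Put $\A=\sEnd\,\M$ and $I=\Hom(\M,\Q)$. Let $Y^\circ\supset U$ be the open set on which $\M$ is locally free. Since $Y$ is regular in codimension two, the complement of $Y^\circ$ is a finite set of closed points.

Each sheaf $\OO(kD)/\OO$ has depth two at the closed points of its support. So every morphism from a coherent sheaf to $\PP$ that is defined on $Y^\circ$ extends uniquely to $Y$. On $Y^\circ$ we have $\M\otimes\M^\vee\cong\A\cong\A^\vee$, and therefore
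\[ I=\Hom(\M\otimes\M^\vee,\PP)\cong H^0(Y^\circ,\A\otimes\PP)\cong\Hom(\A,\PP). \]
By (\ref{local}) the last group is $\Ext^1_Z(\A,\OO_Y)$. Lemma \ref{duality}(a) thus gives
\begin{equation}\label{H2}
I\cong\Hom_R(H^2(Y,\A),J).
\end{equation}
The module $H^2(Y,\A)$ is supported on $\pi(E)\subset\Sigma$, so it vanishes if and only if $I$ does. In particular $I=0$ when $\M$ is a partial tilting bundle.

Conversely, assume $I=0$. By (\ref{local}), $H^0(Y^\circ,\A\otimes\PP)$ is the first cohomology of $\A$ on $Y^\circ$ with supports in $Z$. Together with Lemma \ref{generic} this yields an exact sequence
\[ 0\to H^0(Y^\circ,\A)\to\Lambda\to I\to H^1(Y^\circ,\A)\to0. \]
Hence $H^0(Y^\circ,\A)=\Lambda$ and $H^1(Y^\circ,\A)=0$. Both outer terms of the exact sequence
\[ H^1(Y^\circ,\A)\to\bigoplus_{y\notin Y^\circ}H^2_y(\A)\to H^2(Y,\A) \]
now vanish. So for $y\notin Y^\circ$ the reflexive module $\A_y$ has depth three, which means that $\M_y$ is a modifying $\OO_{Y,y}$-module. By Theorem \ref{Dao} it is free. We conclude that $Y^\circ=Y$.

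The fibres of $\pi$ have dimension at most two, so $H^i(Y,\A)=0$ for all $i>0$.
\eop

\subsection{There is a lattice $\M$ for which all $I_C$ vanish.}\label{existence}

{\bf Proof.}
We construct a lattice with
\begin{equation}\label{separate}
\Hom(\M,\F)=0\qquad\mbox{and}\qquad\Hom(\T,\Q)=0.
\end{equation}
This suffices. Indeed, every morphism $\M\to C$ then lands in the torsion part of $C$ for the pair $(\T,\F)$, and every morphism $C\to\Q$ vanishes on that part.

The sheaf $\N|_D$ is zero or pure of dimension two, because $\N$ is reflexive. By Lemma \ref{divisor} there is an $a\geq0$ such that $\N(-kD)|_D\in\T$ and $\N(kD)|_D\in\F$ for all $k\geq a$.
Let $\M\subset\N(aD)$ be the preimage of the torsion part of $\N(aD)/\N(-aD)$ for the pair $(\T,\F)$. Since $\T$ and $\F$ are closed under extensions,
\[ \M/\N(-kD)\in\T\qquad\mbox{and}\qquad\N(kD)/\M\in\F\qquad\mbox{for all }k\geq a. \]
The associated points of $\N(aD)/\M$ have codimension one. So $\M$ is reflexive by the depth lemma, and it is a lattice.

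A sheaf in $\F$ is supported on $E$. Any morphism from $\M$ to it therefore factors through some $\M/\N(-kD)\in\T$, and is zero. This proves the first half of (\ref{separate}).

The sheaf $\Q$ is the union of the sheaves $\Q_k=\sHom(\M^\vee,\OO(kD)/\OO)$, which have no non-zero subsheaves of dimension less than two. Each $\Q_k$ contains $\M(kD)/\M$ with finite colength, and $\M(kD)/\M$ lies in $\F$ as a subsheaf of $\N((k+a)D)/\M$.
A non-zero subsheaf of $\Q_k$ meets $\M(kD)/\M$ in a non-zero sheaf with the same value of $\delta$. Thus $\Q_k\in\F$, which proves the second half.
\eop

From now on $\M$ is this lattice. By \ref{criterion} it is a partial tilting bundle with endomorphism algebra $\Lambda$. We have adjoint $R$-linear functors
\[ \Psi=-\otimes^{\rm L}_\Lambda\M,\qquad\Phi=\RHom(\M,-) \]
between $D^-(\mod\Lambda)$ and $D^-(\coh Y)$, and the unit ${\rm id}\to\Phi\Psi$ is an isomorphism. We write $\Phi^i=H^i\circ\Phi$.
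For a closed point $y$, let $\OO_y$ be its skyscraper sheaf and put $V_y=\Phi(\OO_y)$. This is the fibre of $\M^\vee$ at $y$, a $\Lambda$-module of dimension vector $v$.

\begin{lem}\label{twoterm}
{\rm (a)} For $K\in D^-_c(Y)$ and every $i$ there is an exact sequence
\[ 0\to\Phi^1H^{i-1}_\B(K)\to\Phi^iK\to\Phi^0H^i_\B(K)\to0, \]
and $\Phi K=0$ implies $\Phi H^i_\B(K)=0$.

{\rm (b)} Let $V$ be a $\Lambda$-module of finite length and $B_i=H^{-i}_\B(\Psi V)$. Then $\Phi B_i=0$ for $i\neq0,1$, and there is an exact sequence of modules
\[ 0\to\Phi(B_1[1])\to V\to\Phi(B_0)\to0. \]
\end{lem}

{\bf Proof.}
The functor $\Phi$ sends sheaves to complexes with cohomology in degrees $0,1,2$. By (\ref{separate}), $\Phi^0$ vanishes on $\F$. For $C\in\T$, Lemma \ref{duality}(b), (\ref{shift}) and (\ref{separate}) give
\[ (\Phi^2C)^*\cong\Hom(C,\M[1])=\Hom(C,\Q)=0. \]
So $\Phi$ sends $\B$ to complexes with cohomology in degrees $0$ and $1$. Applying $\Phi$ to the truncation triangles of $K$ gives (a). Unbounded complexes cause no difficulty, since $\Phi$ has finite cohomological dimension. Part (b) is the case $K=\Psi V$, where $\Phi K=V$.
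\eop

\subsection{Under the hypothesis of Theorem \ref{main}, the bundle $\M$ is tilting.}\label{generation}

{\bf Proof.}
We first show that an object $B\in\B$ with $\Phi B=0$ is zero.

\medskip
{\bf Case 1:} The algebra $\Lambda$ is an NCCR.\medskip\\
We use the Calabi--Yau property as in \cite{BKR}. For a closed point $y$ the complex $P=\Psi V_y$ is perfect and non-zero. Complete the counit to a triangle
\[ P\to\OO_y\to K\to P[1] \]
in $D^b_c(Y)$. Then $\Phi K=0$, so $\Hom(K,P[1])\cong\Hom(P,K[2])^*=0$. The triangle splits, and since $\OO_y$ is indecomposable we get $\OO_y\cong\Psi V_y$.
It follows that $\RHom(\OO_y,B)=\RHom_\Lambda(V_y,\Phi B)=0$ for every closed point $y$. A bounded complex with coherent cohomology and this property is zero.

\medskip
{\bf Case 2:} The algebra $\Lambda$ is derived equivalent to $Y$.\medskip\\
Let $N(Y)$ be the quotient of the Grothendieck group of $D^b_c(Y)$ by the classes on which $\chi(P,-)$ vanishes for all perfect $P$. Define $N(\Lambda)$ in the same way from the complexes with cohomology of finite length.
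Both groups are torsion-free, and $N(\Lambda)$ embeds in $\ZZ^n$ because the decomposition is full.

In either bounded derived category, the perfect complexes are the homologically finite objects (see \cite[Section 2.3]{IW2}). The complexes supported over finitely many closed points of $X$ are the objects with finite-dimensional endomorphism algebra. A derived equivalence preserves both classes, so $N(Y)\cong N(\Lambda)$.

Since $\chi(P,\Phi K)=\chi(\Psi P,K)$, the functor $\Phi$ induces a homomorphism $N(Y)\to N(\Lambda)$. It is surjective by Lemma \ref{twoterm}(b), and hence injective.
So $\Phi B=0$ forces the class of $B$ in $N(Y)$ to vanish, and with it $\delta(B)$ and $\chi(B)$. By (\ref{positive}) we get $B=0$.

\medskip
In both cases Lemma \ref{twoterm}(a) shows that $\Phi$ kills no non-zero object of $D^-_c(Y)$.
Suppose that $K\in D^-(\coh Y)$ and $\Phi K=0$. The tensor product of $K$ with the Koszul complex on generators of a maximal ideal of $R$ lies in $D^-_c(Y)$ and is killed by $\Phi$, so it is zero. By Nakayama's lemma $K=0$.

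Applying this to the cone of the counit, we see that $\Phi$ and $\Psi$ are inverse equivalences. In particular each $\OO(kH)$ is represented by a bounded above complex in $\add\M$. These line bundles generate the derived category of quasi-coherent sheaves, so $\M$ does too.
\eop

\subsection{There is a generic $\theta$ whose stable modules of dimension vector $v$ are exactly the modules $V_y$.}\label{stability}

{\bf Proof.}
Let $V$ be a module of finite length. By \ref{generation} and Lemma \ref{twoterm}(b) there is a triangle
\[ B_1[1]\stackrel{x}{\longrightarrow}\Psi V\longrightarrow B_0\longrightarrow B_1[2] \]
with $B_0,B_1\in\B$, in which $\Phi(x)$ is a monomorphism of modules.

As $\M$ is tilting, $\Phi$ preserves perfect complexes. Since the decomposition is full, each of the functions
\[ V\mapsto\chi(\Psi V(kH))=\chi(\Phi\OO(-kH),V) \]
is an integral linear form in the dimension vector. For $k=0$ this form takes the value $1$ on $v$, so $v$ is indivisible. We also obtain a real linear form $\theta_s$ on $\ZZ^n$ with
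\[ \theta_s(V)=\delta(\Psi V)=\delta(B_0)-\delta(B_1),\qquad\theta_s(v)=0. \]

Suppose first that $0\neq V\subsetneq V_y$, and let $g:\Psi V\to\OO_y$ correspond to the inclusion. The composite $gx$ is a morphism from $\B[1]$ to $\B$, so it vanishes. But $\Phi(g)$ and $\Phi(x)$ are monomorphisms. Hence $B_1=0$ and $\Psi V\in\B$.
By (\ref{positive}) we have $\theta_s(V)\geq0$. Equality would make $\Psi V$ a sheaf of finite length, and then $\dim V$ would be a multiple of $\rk M=\dim V_y$, which is impossible. Thus $V_y$ is $\theta_s$-stable.

Suppose now that $V$ is $\theta_s$-semistable of dimension vector $v$. On the submodule $\Phi(B_1[1])$ the form $\theta_s$ takes the value $-\delta(B_1)$. By semistability and (\ref{positive}), $B_1$ is a sheaf of finite length. Then both $\Phi(B_1)$ and $\Phi(B_1)[1]$ are modules, so $B_1=0$.
Now $\delta(B_0)=\theta_s(V)=0$, so $\Psi V=B_0$ is a sheaf of finite length. Its length is one because $\dim V=\rk M$. Hence $V\cong V_y$ for a unique closed point $y$.

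Finally, choose an integral $\theta$ in a chamber whose closure contains $\theta_s$. Among modules of dimension vector $v$, the $\theta_s$-stable ones are $\theta$-stable, and the $\theta$-stable ones are $\theta_s$-semistable. So all three classes consist of the modules $V_y$.
\eop

\subsection{The family $\M^\vee$ identifies $Y$ with $\Mod_\theta$.}

{\bf Proof.}
The fibres of $\M^\vee$ at closed points are $\theta$-stable, and stability is an open condition. By Theorem \ref{King} we obtain a morphism $f:Y\to\Mod_\theta$ of projective $R$-schemes. It is bijective on closed points by \ref{stability}.

Let $A$ be a commutative local $\CC$-algebra of finite dimension $\ell$, with maximal ideal $\mathfrak n$. Let $\mathcal V$ be the family given by an $A$-point of $\Mod_\theta$, and let $V_y$ be its closed fibre.
As a $\Lambda$-module, $\mathcal V$ is an iterated extension of $\ell$ copies of $V_y$. So $C=\Psi\mathcal V$ is a sheaf of length $\ell$ supported at $y$, and $A$ acts on it.
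The functor $\Phi$ is exact on sheaves of finite length, so $\Phi(C/\mathfrak nC)=\mathcal V/\mathfrak n\mathcal V=V_y$. Thus $C$ is a cyclic $A$-module of length $\ell$, that is, a free $A$-module of rank one.

The action of $\OO_{Y,y}$ on $C$ is therefore a homomorphism $\OO_{Y,y}\to\End_A(C)=A$. It defines the unique morphism $h:\Spec A\to Y$ with $h_*\OO\cong C$ as sheaves with an $A$-action. For any morphism $h:\Spec A\to Y$ we have $h^*\M^\vee=\Phi(h_*\OO)$. So $h$ is also the unique $A$-point of $Y$ with $h^*\M^\vee\cong\mathcal V$.

Hence $f$ is bijective on $A$-points for every such $A$, and it induces isomorphisms on the completed local rings at closed points. It is then proper, \'etale and bijective on closed points, so it is an isomorphism. This completes the proof of Theorem \ref{main}.
\eop

\begin{rem}\rm
It is not enough to assume that $M$ is maximal among modifying modules. The following example is taken from \cite{D}. Blowing up the origin gives a crepant resolution of the hypersurface $x^3+y^3+z^3+w^4=0$. This hypersurface is $\mathbb Q$-factorial, so by Theorem \ref{Dao} its modifying modules are projective. They produce no moduli space other than $X$.
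\end{rem}

Subsections \ref{criterion} and \ref{existence} did not use the hypothesis of Theorem \ref{main}, so they prove the following.

\begin{cor}
Let $M$ be a modifying $R$-module and $Y$ a minimal model of $X$. Then $Y$ carries a partial tilting bundle that agrees with $M$ where $\pi$ is an isomorphism, and whose endomorphism algebra is $\End_R(M)$.
\end{cor}

\section{Windows, cells and walls}

The bundle $\M$ and the parameter $\theta_s$ are constructed from $H$ and $s$. In this section we make this dependence explicit, under the hypothesis of Theorem \ref{main}. The idempotents $e_i$ give a decomposition $\M=\M_1\oplus\cdots\oplus\M_n$. We begin with the simplest case in which $E$ is not empty.
\bigskip

{\bf Example:} Let $R$ be the ring of invariants of $M=\CC[x,y,z]$ under the scalar action of the cube roots of unity. Its crepant resolution $Y$ is the total space of $\OO(-3)$ over $E=\mathbb P^2$, and $\OO(E)=\OO(-3)$. For the hyperplane class $H$ we have
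\[ \delta(\OO_E(a))=a+\tfrac32-s. \]
A summand $\OO(a)$ of $\M$ must satisfy $\OO_E(a)\in\T$ and $\OO_E(a-3)\in\F$. So $\M$ is the sum of the three line bundles in the window $|a-s|<\frac32$.

For $-\frac32<s<-\frac12$ this gives $\M=\OO\oplus\OO(-1)\oplus\OO(-2)$. The simple modules at the first and third vertices correspond to $\OO_E(-3)[2]$ and $\OO_E(-2)$, so
\[ \theta_s=\left(-\tfrac32-s,\ 2+2s,\ -\tfrac12-s\right). \]
As $s$ runs through this interval, the ray of $\theta_s$ crosses the cone $\theta_1<0<\theta_3$. The next two intervals give the two cones obtained from it by rotating the McKay quiver.

\subsection{Summands of rank one}

For abelian groups and for dimer models all $M_i$ have rank one. The window of the example is then replaced by a translate of the Voronoi cell of the quadratic form $G\mapsto-G^2\cdot H$ on the divisors supported on $E$.

\begin{prop}
Assume that $Y$ is smooth and that $M_i$ has rank one. Among the line bundles that differ from $(\pi^*M_i)^{\vee\vee}$ by a divisor supported on $E$, the bundle $L=\M_i$ is the only one such that
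\[ 2\,(L-sH)\cdot G\cdot H<-G^2\cdot H \]
for every non-zero divisor $G$ supported on $E$.
\end{prop}

{\bf Proof.}
Put $q_L(G)=\frac12G^2\cdot H+(L-sH)\cdot G\cdot H$. The canonical class of $Y$ is trivial on the fibres of $\pi$. So for effective $G$ the Riemann--Roch theorem gives
\[ \delta(L(G)/L)=q_L(G),\qquad\delta(L/L(-G))=-q_L(-G). \]
Let $L=\M_i$ and let $G$ be effective and non-zero. Then $L(G)/L$ is a subsheaf of $\Q$ and $L/L(-G)$ is a quotient of $\M$. By (\ref{separate}) the first lies in $\F$ and the second in $\T$. Neither has finite length, so $q_L(\pm G)<0$.

Write an arbitrary non-zero $G$ as $G_+-G_-$, with $G_\pm$ effective and without common components. Then
\[ q_L(G)=q_L(G_+)+q_L(-G_-)-G_+\cdot G_-\cdot H<0. \]
Uniqueness follows from the identity $q_{L(G)}(-G)=-q_L(G)$.
\eop

\subsection{Partial resolutions}

For an integral parameter $\eta$ with $\eta(v)=0$, possibly on a wall, let $\overline\Mod_\eta$ be the coarse moduli space of $\eta$-semistable modules of dimension vector $v$ \cite{Ki}. It is projective over $X$. It is isomorphic to $X$ over the open set where $M$ is locally free, so exactly one of its irreducible components dominates $X$.

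\begin{prop}
Let $Y\to Y'\to X$ be a factorization of $\pi$ into projective birational morphisms with $Y'$ normal. Then there is an $\eta$ such that $Y'$ is the normalization of the component of $\overline\Mod_\eta$ that dominates $X$.
\end{prop}

{\bf Proof.}
Let $\mathcal C$ be a chamber whose moduli space is $Y$, with universal family $\mathcal V$. As in \cite{CI,BCZ}, consider the linear map
\[ L_{\mathcal C}(\eta)=\sum_i\eta_i\,c_1(\mathcal Ve_i) \]
from $v^\perp$ to the space of real divisor classes on $Y$ modulo numerical equivalence over $X$.
For the chamber chosen in \ref{stability} we may take $\mathcal V=\M^\vee$. Since $\theta_s(v)=0$, every integral curve $\Gamma$ in a closed fibre of $\pi$ satisfies
\[ L_{\mathcal C}(\theta_s)\cdot\Gamma=\sum_i(\theta_s)_i\,\chi(\M_i,\OO_\Gamma)=\theta_s(\Phi\OO_\Gamma)=\delta(\OO_\Gamma)=H\cdot\Gamma. \]
The ample divisor $H$ was arbitrary. So every ample divisor lies in one of the finitely many rational polyhedral cones $L_{\mathcal C}(\overline{\mathcal C})$. These cones are closed, so every nef divisor lies in one of them too.

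We apply this to the pull-back of an ample divisor on $Y'$. A positive multiple of it equals $L_{\mathcal C}(\eta)$ for some such chamber $\mathcal C$ and some integral $\eta\in\overline{\mathcal C}$.
The family $\mathcal V$ is $\eta$-semistable and defines a morphism $Y\to\overline\Mod_\eta$. The natural ample class of the geometric invariant theory quotient pulls back to a positive multiple of $L_{\mathcal C}(\eta)$. So this morphism contracts exactly the curves that $Y\to Y'$ contracts.
Its Stein factorization is therefore a finite morphism $Y'\to\overline\Mod_\eta$. This morphism is birational onto the component that dominates $X$, and $Y'$ is normal.
\eop

\end{document}
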